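\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\F}{\mathbb{F}_q}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tr}{^{\mathsf T}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\newtheorem{dfn}{Definition}[section]
\numberwithin{equation}{section}

\title{Entropy-driven cutoff for random row operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take an $n\times n$ matrix over $\F$, add a random nonzero multiple of a random row to another random row, and repeat. We prove that this walk on $\mathrm{SL}_n(\F)$ has total variation cutoff at time $n^2/\log_q(nq)$ whenever $\ln q\le n^{o(1)}$. For $q=2$ it is the transvection walk of Diaconis and Saloff-Coste, also known as the random CNOT circuit. Its mixing time is therefore asymptotic to $n^2/\log_2 n$, and so to the diameter of the Cayley graph. More generally, we determine the mixing curve on this time scale from every initial distribution. The mechanism is an entropic drift: the information held by the chain decreases, until it runs out, at the largest rate that counting allows. We deduce cutoff on all large homogeneous spaces of the group, and we show that the walk is asymptotically geodesic up to its mixing time.
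\end{abstract}

\section{Introduction and Main Results}

This paper determines the mixing time of the random walk on invertible matrices generated by elementary row operations, and proves that the walk has cutoff, meaning that its distance from equilibrium drops from one to zero in a comparatively negligible time. General accounts of cutoff can be found in \cite{Dia,LP}.

Lancia, Nardi and Scoppola \cite{LNS} proposed that chains with a uniform stationary measure owe their cutoff to a drift of entropic origin, which carries them to the typical part of the state space at an almost deterministic time. They were particularly interested in systems that cannot be reduced to one dimension. Our main results, Theorems~\ref{thm:main} and~\ref{thm:general}, establish this picture for a classical chain with $n^2$ strongly interacting coordinates. As far as we know, even the order of its mixing time was open.

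Section~\ref{sec:frame} fixes the notation, and Section~\ref{sec:times} explains the cutoff-time and reviews earlier work. The results are stated in Section~\ref{sec:key} and discussed in Section~\ref{sec:disc}. Section~\ref{sec:proof} contains the proofs and Section~\ref{sec:apps} the applications. Two auxiliary estimates are proved in the appendices.

\subsection{Framework and notation}\label{sec:frame}

Throughout, $q=q(n)$ is a sequence of prime powers with
\begin{equation}\label{eq:q}
\ln q\le n^{o(1)} .
\end{equation}
For instance, $q$ may be constant or polynomial in $n$. The symbol $\log$, the Shannon entropy $H$ and the mutual information $I(\cdot\,;\cdot)$ are always \emph{in base $q$}. We put
\[
\Lambda=\log(nq)=1+\log n,\qquad T_n=\frac{n^2}{\Lambda}.
\]
Let $G=\mathrm{SL}_n(\F)$ and let $\pi$ be the uniform measure on $G$. Note that $n^2-3\le\log|G|\le n^2$. A \emph{row operation} is a matrix
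\[
E_{ij}(c)=I+c\,e_ie_j\tr,\qquad i\ne j,\quad c\in\F^\times,
\]
with \emph{target} $i$ and \emph{source} $j$. Our chain is
\[
X_t=g_t\cdots g_1X_0 ,
\]
where the $g_t$ are uniform row operations, independent of each other and of $X_0\in G$. The law of $X_t$ is denoted by $\mu^t$. The law of a product $g_t\cdots g_1$ is invariant under inversion, transposition and conjugation by monomial matrices. The \emph{weight} of a vector is its number of nonzero coordinates.

\begin{dfn}
The chains have \emph{cutoff at time $t_n$} if, for every $\varepsilon\in(0,1)$,
\[
\dtv(\mu^{\lfloor(1-\varepsilon)t_n\rfloor},\pi)\to1
\qquad\text{and}\qquad
\dtv(\mu^{\lceil(1+\varepsilon)t_n\rceil},\pi)\to0 .
\]
\end{dfn}

\begin{dfn}
The \emph{information} at time $t$, its mean and its \emph{drift} are
\[
\iota_t=\log\frac{\mu^t(X_t)}{\pi(X_t)},\qquad
D_t=\E\,\iota_t=\log|G|-H(X_t),\qquad
\Delta_t=D_t-D_{t+1}\ge0 .
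\]
\end{dfn}

Error terms $o(\cdot)$ and the phrase ``$n$ large'' may depend on the sequence $q(n)$ and on parameters declared fixed. They never depend on the initial law.

\subsection{Cutoff-times and entropy}\label{sec:times}

There are about $n^2q$ row operations, but most pairs of them commute. Consequently only about $(nq)^t$ matrices can be reached in $t$ steps, and the chain cannot mix before time $T_n$. This count is due to Christofides \cite{Chr}. For fixed $q$, the elimination algorithm of Andr\'en, Hellstr\"om and Markstr\"om \cite{AHM} reduces every matrix in $(1+o(1))T_n$ operations; see also \cite{PMH}. The question is whether operations chosen at random are equally efficient.

For $q=2$, Diaconis and Saloff-Coste \cite{DS1} bounded the mixing time by $O(n^4)$. Kassabov \cite{Kas} showed that the spectral gap has order $1/n$, which gives $O(n^3)$. Ben-Hamou \cite{BH} obtained $O(n^2\ln n)$ from a logarithmic Sobolev inequality, and this is the best earlier bound known to us. A single column of $X_t$ can be lumped, as in \cite{LNS}, onto a birth-and-death chain. It was studied by Chung and Graham \cite{CG}, and Ben-Hamou and Peres \cite{BP} proved that it has cutoff at $\frac32 n\ln n$. We know of no such lumping for the whole matrix.

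Cutoff at a time dictated by entropy has mostly been proved by exploiting a random environment \cite{BLPS,BCS} or an optimal spectral bound \cite{LuP}. There are also general criteria based on curvature or on local Poincar\'e inequalities \cite{Sal,PS}, and recent results for abelian groups, nilpotent groups and random generating sets \cite{BHS,HHS,Zhu}. Our walk has explicit generators on a quasisimple group, and we do not use these methods.

\subsection{Key results}\label{sec:key}

\begin{thm}\label{thm:main}
Assume \eqref{eq:q}. From any fixed matrix, the chain has cutoff at time
\[
T_n=\frac{n^2}{1+\log_q n}.
\]
In particular, the transvection walk on $\mathrm{SL}_n(\mathbb F_2)$ has cutoff at $n^2/\log_2n$.
\end{thm}

This is a special case of the next result. It says that the distance from equilibrium at time $t$ is essentially the probability that the initial information exceeds $\Lambda t$.

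\begin{thm}\label{thm:general}
Assume \eqref{eq:q}. For every $\varepsilon\in(0,1)$ there is $\delta>0$ such that, for $n$ large, every initial law and every $t\ge0$,
\begin{align}
\dtv(\mu^t,\pi)&\ge\PP\big(\iota_0>(1+\varepsilon)\Lambda t+n^{2-\delta}\big)-\varepsilon,\label{eq:low}\\
\dtv(\mu^t,\pi)&\le\PP\big(\iota_0>(1-\varepsilon)\Lambda t-n^{2-\delta}\big)+\varepsilon.\label{eq:up}
\end{align}
\end{thm}

\begin{crl}\label{crl:coset}
Let $K=K_n$ be subgroups of $G$ with $\log[G:K]\ge n^{2-o(1)}$. From any starting point, the chain $X_tK$ on $G/K$ has cutoff at time $\log[G:K]/\Lambda$.
\end{crl}

\subsection{Discussion of Theorem~\ref{thm:general}}\label{sec:disc}

The main step is Proposition~\ref{prp:drift}. For small fixed $a>0$, it says that if the information exceeds $n^{2-a}$, then shortly afterwards the drift is at least about $\Lambda$, whatever the current law is.

The drift measures how much the new state reveals about the last operation. To bound it from below we apply about $n^{1+a}$ commuting operations at once, and show that almost all of them can be recovered from the result. We may reveal the preceding $O(n\ln n)$ steps, because their entropy is negligible in comparison. Conjugation by those steps turns each row operation into a matrix $I+u\varphi\tr$, where $u$ and $\varphi$ are sparse random vectors of large weight. Such matrices move a typical point of any small set out of that set, and this makes recovery possible.

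The last $n^{2-a}$ units of information need a second idea. A random matrix with much information cannot be insensitive both to erasing a random row and to erasing a random column (Lemma~\ref{lmm:rc}). On the other hand, the effect of either erasure is bounded by that of $n^{1+o(1)}$ steps of the chain. Lemma~\ref{lmm:rc} is an elementary entropic relative of the expansion theorems in \cite{KMS,EKL}, which we do not need. The use of abelian subgroups of row operations is familiar from work on Kazhdan constants \cite{Kas}.

\begin{rmk}
No bound on the $\ell^2$ distance can give Theorem~\ref{thm:main}. The first row is untouched at time $t$ with probability $(1-1/n)^t$. Hence the $\ell^2$ mixing time is at least $(\frac12-o(1))n^2\ln q$, which exceeds $T_n$ by a factor of order $\ln(nq)$.
\end{rmk}

\begin{rmk}
We do not determine the order of the cutoff-window. We also do not find the sharp mixing time when the initial information is below $n^{2-c}$ for a fixed $c>0$.
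\end{rmk}

\section{Proof of Main Results}\label{sec:proof}

We begin with two standard tools. Let a finite group act on a finite set, let $Y$ be a random point of the set, and let $\xi$ be an independent random group element. The \emph{gain} of $\xi$ on $Y$ is
\[
\Gamma(\xi;Y)=H(\xi Y)-H(Y)=I(\xi;\xi Y)\ge0 .
\]
Thus $\Delta_t=\Gamma(g_{t+1};X_t)$. When a gain appears under an expectation, the variables being averaged are frozen while the gain is computed. All our groups will consist of affine bijections of the matrix space $\M=\F^{n\times n}$. Part (i) of the next lemma goes back to Kaimanovich and Vershik \cite{KV}.

\begin{lmm}\label{lmm:gain}
Let $Y,\xi,\zeta,h$ be independent.
\begin{enumerate}
\item[(i)] If $\xi$ and $\zeta$ commute almost surely, then $\Gamma(\xi;\zeta Y)\le\Gamma(\xi;Y)$. Hence $\Gamma(\xi\zeta;Y)\le\Gamma(\xi;Y)+\Gamma(\zeta;Y)$.
\item[(ii)] $\E_h\Gamma(h^{-1}\xi h;Y)\le\Gamma(\xi;hY)+\Gamma(h;Y)$.
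\end{enumerate}
\end{lmm}

\begin{proof}
By data processing, $I(\xi;\zeta\xi Y)\le I(\xi;\xi Y)$. Together with the identity $\Gamma(\xi\zeta;Y)=\Gamma(\xi;\zeta Y)+\Gamma(\zeta;Y)$, this gives (i). For (ii), use $H(h^{-1}\xi hY\mid h)=H(\xi hY\mid h)\le H(\xi hY)$.
\end{proof}

\begin{lmm}\label{lmm:hyp}
Let $C\subseteq\F^N$ be nonempty with $|C|\le q^{N-d}$, where $d\ge0$. Let $x$ be uniform in $C$, and let $z$ be an independent uniform vector of weight $k$, with $1\le k\le N/4$. Then
\[
\PP(x+z\in C)\le(N+1)\exp\Big(-\frac{kd}{6N}\Big).
\]
\end{lmm}

\begin{proof}
Let $Q_\theta$ resample each coordinate uniformly with probability $1-e^{-\theta}$. The logarithmic Sobolev constant of this semigroup is $(1-2/q)/\ln(q-1)$, or $1/2$ if $q=2$ \cite{DS2}. It is therefore at least $\alpha=1/(3\ln q)$. Hypercontractivity \cite{DS2} gives $\|Q_{\theta/2}f\|_2\le\|f\|_{1+e^{-2\alpha\theta}}$ for the uniform measure. Take $f=\mathbf 1_C$ and $\theta\le1$. The probability that $Q_\theta$ keeps $x$ in $C$ is then at most
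\[
q^{-d\tanh(\alpha\theta)}\le e^{-d\theta/6}.
\]
Choose $\theta$ with $(1-e^{-\theta})(1-1/q)=k/N$, so that $k/N\le\theta\le\ln2$. The displacement produced by $Q_\theta$ is uniform given its weight. The weight is binomial with mode $k$, so it equals $k$ with probability at least $1/(N+1)$.
\end{proof}

\subsection{Information cannot decrease faster than $\Lambda$}

The first assertion below is essentially the count of \cite{Chr}.

\begin{lmm}\label{lmm:count}
At most $e^n(22nq)^t$ matrices are products of $t$ row operations. Consequently, for fixed $\eta>0$, $n$ large, every initial law and every $t$,
\[
\PP\big(\iota_t\ge\iota_0-(1+\eta)\Lambda t-3n\big)\ge1-1/n .
\]
\end{lmm}

\begin{proof}
In a word of length $t$, define the depth of an operation as one plus the largest depth of an earlier operation that shares an index with it, or as $1$ if there is none. Operations of equal depth have disjoint index pairs, and sorting the word by depth does not change its product.

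Let $k_l$ be the number of operations of depth $l$, and put $k_0=n$. Given the operations of depth $l-1$, there are at most $4k_{l-1}nq$ candidates for each operation of depth $l$. For given $k_1,k_2,\dots$, the number of products is thus at most
\[
\prod_{l\ge1}\frac{(4k_{l-1}nq)^{k_l}}{k_l!}\le(4nq)^t\prod_{l\ge1}e^{k_{l-1}}\le e^n(4enq)^t .
\]
There are at most $2^t$ sequences $(k_l)$, and $8e<22$.

Let $B_t$ be the set of these products and let $\rho$ be the law of $g=g_t\cdots g_1$. We have $\mu^t(X_t)\ge\rho(g)\mu^0(X_0)$, and $\rho(g)\ge1/(n|B_t|)$ with probability at least $1-1/n$. Finally, $\log(n|B_t|)\le(1+\eta)\Lambda t+3n$ for $n$ large.
\end{proof}

\subsection{The drift}

For $u\in\F^n\setminus\{0\}$, the \emph{$u$-fibre} through $x\in\M$ is the set $\{x+u\psi\tr:\psi\in\F^n\}$. The next lemma says that a small set cannot be dense in many fibres. Its proof is the usual passage to a subgraph of large minimal degree, followed by a count of paths.

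\begin{lmm}\label{lmm:rich}
Let $A\subseteq\M$ be nonempty, let $L,\eta>0$ and let $b\le n$ be a positive integer. Call $(x,u)$ \emph{rich} if the $u$-fibre through $x$ contains at least $L$ points of $A$. Let $\omega$ be a probability measure on a set of at most $Q$ nonzero vectors, giving mass less than $\eta$ to every subspace of dimension less than $b$. Suppose that $(x,u)$ is rich with probability greater than $2\eta$ when $x$ is uniform in $A$ and $u\sim\omega$ is independent of $x$. Then $|A|\ge(\eta L/Q)^b$.
\end{lmm}

\begin{proof}
Give each rich pair $(x,u)$ with $x\in A$ and $\omega(u)>0$ the mass $\omega(u)$. The total mass exceeds $2\eta|A|$. Apply the following two rules for as long as they delete something.
\begin{itemize}
\item If the remaining pairs at a point $x$ have mass less than $\eta$, delete them.
\item If a $u$-fibre carries fewer than $\eta L$ remaining pairs $(\cdot,u)$, delete them.
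\end{itemize}
The first rule removes mass at most $\eta|A|$ in all. So does the second, because for each $u$ there are at most $|A|/L$ rich fibres. Hence some pairs survive.

Start at a point $x_0$ that has a surviving pair. For $k=1,\dots,b$, choose by a fixed rule a surviving pair $(x_{k-1},u_k)$ with $u_k\notin\mathrm{span}(u_1,\dots,u_{k-1})$. This is possible because the span has mass less than $\eta$. Then let $x_k$ be any point of the same $u_k$-fibre such that $(x_k,u_k)$ survives. We obtain at least $(\eta L)^b$ sequences $(x_1,\dots,x_b)$.

We have $x_k-x_{k-1}=u_k\psi_k\tr$ with linearly independent $u_k$. So each sequence is determined by $x_b$ and $u_1,\dots,u_b$, and there are at most $|A|Q^b$ sequences.
\end{proof}

\begin{prp}\label{prp:drift}
Fix $0<a\le1/100$ and let $\tau=\lceil6an\ln n\rceil$. For $n$ large, every initial law and every $t\ge0$,
\[
\Delta_{t+\tau}\ge\big(\PP(\iota_t\ge n^{2-a})-40a\big)\Lambda .
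\]
\end{prp}

\begin{proof}
By the Markov property we may take $t=0$. Write $X=X_0$, $p=\PP(\iota_0\ge n^{2-a})$ and $h=g_\tau\cdots g_1$. Set
\[
w=n^{2a},\quad W=n^{7a},\quad r=\lfloor n^{1-19a}\rfloor,\quad m=\lceil n^{20a}\rceil,\quad d=\lfloor n^{1-a}/10\rfloor .
\]
These choices give
\begin{equation}\label{eq:par}
\tau=o(rm),\quad m^2=o(r),\quad rW=o(d),\quad \Lambda W=o(d),\quad \frac{wd}{6n}\ge\frac{n^a}{100}.
\end{equation}

\medskip\noindent\emph{Step 1: many commuting operations.}
Choose $2r$ distinct indices $i_1,\dots,i_r,j_1,\dots,j_r$ uniformly at random. A \emph{draw} is a uniform vector of weight one in $\F^r$. Let $c_1,\dots,c_r$ be independent, each a sum of $m$ independent draws, and put
\[
\xi=I+\sum_{l,k\le r}c_l(k)\,e_{i_l}e_{j_k}\tr .
\]
Given the indices, $\xi$ is a product of $rm$ independent commuting row operations. Without this conditioning, each of them is a uniform row operation. Conditioning reduces entropy, so Lemma~\ref{lmm:gain}(i) gives $\E\,\Gamma(\xi;hX)\le rm\Delta_\tau$, the expectation being over the indices. Moreover $\Gamma(h;X)\le H(h)\le2\tau\Lambda$. By Lemma~\ref{lmm:gain}(ii),
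\begin{equation}\label{eq:step1}
rm\,\Delta_\tau\ge\E\,\Gamma(h^{-1}\xi h;X)-2\tau\Lambda ,
\end{equation}
where now both $h$ and the indices are frozen.

Let $u_l$ and $\varphi_k$ be the vectors $h^{-1}e_{i_l}$ and $h\tr e_{j_k}$, each multiplied by an independent uniform element of $\F^\times$. Then $\varphi_k\tr u_l=0$ for all $k,l$. Define
\[
V_l(c)=I+u_l\Big(\sum_kc(k)\varphi_k\Big)\tr,\qquad c\in\F^r .
\]
The scalars can be absorbed into the draws, so in \eqref{eq:step1} we may replace $h^{-1}\xi h$ by $V_r(c_r)\cdots V_1(c_1)$ and freeze just the $2r$ vectors. Let
\[
Z_l=X+\sum_{l'<l}u_{l'}\psi_{l'}\tr ,
\]
where the $\psi_{l'}$ are independent, uniform in $\F^n$ and not frozen. The translation by $\sum_{l'<l}u_{l'}\psi_{l'}\tr$ commutes with $V_l(c_l)$. It turns $V_{l-1}(c_{l-1})\cdots V_1(c_1)X$ into a matrix with the law of $Z_l$. Telescoping and Lemma~\ref{lmm:gain}(i) therefore give
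\begin{equation}\label{eq:rows}
rm\,\Delta_\tau\ge\sum_{l=1}^r\E\,\Gamma\big(V_l(c_l);Z_l\big)-2\tau\Lambda .
\end{equation}
Since $\tau=o(rm)$, it suffices to show that every term of the sum is at least $(p-39a-o(1))m\Lambda$, uniformly in $l$. Fix $l$, and write $Z=Z_l$ and $V=V_l$.

\medskip\noindent\emph{Step 2: the vectors are sparse and rarely overlap.}
Every row and every column of $h$ and of $h^{-1}$ has weight distributed as the variable $K_\tau$ of Lemma~\ref{lmm:weight}. By that lemma,
\[
\E K_\tau\le2n^{6a},\qquad \E K_\tau^2\le2n^{18a},\qquad \E K_\tau^{-1}\le2n^{-3a}.
\]
So each of our $2r$ vectors has weight in $[w,W]$ with probability $1-O(n^{-a})$.

Take two of the vectors and a coordinate $x$. Given $h$, both are nonzero at $x$ with probability at most $\alpha_x\beta_x/(n(n-1))$. Here each of $\alpha_x,\beta_x$ is the weight of row $x$ of $h^{-1}$ or of column $x$ of $h$. Summing over $x$ and using Cauchy--Schwarz, the two supports meet with probability at most $\E K_\tau^2/(n-1)$. Hence a given vector overlaps some other one with probability $O(n^{-a})$.

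Let $S'$ be the union of the supports of $u_1,\dots,u_{l-1}$, and let $S=S'\cup\mathrm{supp}\,u_l$. Let $\mathcal E$ be the event that $|S|\le d$, that $u_l$ has weight in $[w,W]$, and that $u_l$ vanishes on $S'$. Let $J$ be the set of $k\le r$ such that $\varphi_k$ has weight in $[w,W]$ and its support avoids $S$ and the supports of all other $\varphi_{k'}$. As $\E|S|=o(d)$, we have
\begin{equation}\label{eq:good}
\PP(\mathcal E)=1-o(1),\qquad \E|J|=(1-o(1))r .
\end{equation}

For every monomial matrix $\sigma$, the joint law of the $2r$ vectors is invariant under $u\mapsto\sigma u$, $\varphi\mapsto(\sigma^{-1})\tr\varphi$. Using those $\sigma$ that fix the coordinates in $S'$, respectively in $S$, we obtain two facts.
\begin{enumerate}
\item[(A)] Given $u_1,\dots,u_{l-1}$, the event $\mathcal E$ and the weight of $u_l$, the vector $u_l$ is uniform among the vectors of that weight that vanish on $S'$.
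\item[(B)] Condition on $u_1,\dots,u_l$, on $J$ and on the weights of the $\varphi_k$. Let $c\in\F^r$ have weight $\ell\ge1$ and support in $J$. Then $\sum_kc(k)\varphi_k$ has a fixed weight in $[\ell w,rW]$, and it is uniform among the vectors of that weight that vanish on $S$.
\end{enumerate}

\medskip\noindent\emph{Step 3: reduction to a small set.}
Given $u_1,\dots,u_{l-1}$, the matrix $Z$ is independent of the remaining vectors. Let $\nu$ be its conditional law, and put
\[
\kappa=\lfloor-\log_2\nu(Z)\rfloor,\qquad A=\{z:2^{-\kappa-1}<\nu(z)\le2^{-\kappa}\}.
\]
Given $\kappa$ as well, the law of $Z$ is at most twice the uniform law on $A$. The nonnegative integer $\kappa$ has conditional mean at most $n^2\log_2q$, so its conditional entropy is $O(\Lambda)$.

We have $\nu(Z)\ge q^{-rn}\mu^0(X)$ and $|A|\le2/\nu(Z)$. If $\iota_0\ge n^{2-a}$, it follows that $|A|\le2q^{n^2-n^{2-a}+rn}$. Hence, with probability at least $p$,
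\begin{equation}\label{eq:small}
|A|<q^{n^2-6dn}.
\end{equation}

\medskip\noindent\emph{Step 4: the fibre through $Z$ is not rich.}
Condition as in (A) and on $\kappa$, and assume \eqref{eq:small}. We apply Lemma~\ref{lmm:rich} to the conditional law $\omega$ of $u_l$, with
\[
L=q^{n-3d},\qquad b=n-2d,\qquad \eta=1/n,\qquad Q=(nq)^W .
\]
A subspace of dimension less than $b$ meets the space of vectors vanishing on $S'$ in codimension at least $d$. By Lemma~\ref{lmm:hyp}, applied to this intersection, its $\omega$-mass is at most $(n+1)e^{-n^a/100}<\eta$. By \eqref{eq:par},
\[
(\eta L/Q)^b\ge q^{(n-4d)(n-2d)}>|A| .
\]
Therefore $(Z,u_l)$ is rich with conditional probability at most $4/n$.

\medskip\noindent\emph{Step 5: $Z$ is isolated.}
Call $Z$ \emph{isolated} if $V(c)Z\notin A$ for every nonzero $c$ supported in $J$. Condition as in (B) and on $\kappa$, and assume $\mathcal E$.

The matrices $I+u_lz\tr$ with $z$ vanishing on $S$ form a group isomorphic to $\F^N$, where $N=n-|S|\ge n-d$. The rows outside $S$ of a matrix in $A$ are rows of an invertible matrix, so they are linearly independent. The orbit of such a matrix is therefore a copy of $\F^N$ on which the group acts by translation. This orbit lies in one $u_l$-fibre. If the fibre is not rich, the orbit contains at most $q^{n-3d}\le q^{N-d}$ points of $A$.

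Apply Lemma~\ref{lmm:hyp} in each such orbit, using (B), and take a union bound over $c$. The conditional probability that $(Z,u_l)$ is not rich and $Z$ is not isolated is at most
\[
2\sum_{\ell\ge1}(rq)^\ell(n+1)e^{-\ell n^a/100},
\]
which is $o(1)$ by \eqref{eq:q}. Together with \eqref{eq:good} and Steps 3 and 4, this gives
\begin{equation}\label{eq:iso}
\PP(Z\text{ is isolated})\ge p-o(1).
\end{equation}

\medskip\noindent\emph{Step 6: recovering the operations.}
Freeze the $2r$ vectors. Then
\[
\Gamma(V(c_l);Z)=H(c_l)-H(c_l\mid V(c_l)Z).
\]
With probability $1-o(1)$ the $m$ draws occupy distinct coordinates, and in that case $c_l$ determines them up to order. Hence
\[
H(c_l)\ge m\log\frac{r(q-1)}m-o(m\Lambda)\ge(1-39a-o(1))m\Lambda .
\]

To bound the second term, we supplement $V(c_l)Z$ with the following data: the value of $\kappa$; whether $Z$ is isolated; the number and the list of the draws supported outside $J$; and, if $Z$ is not isolated, all the draws. This determines $c_l$. Indeed, if $Z$ is isolated, $c_l$ is the only vector $c$ that has the prescribed values outside $J$ and satisfies $V(c)^{-1}V(c_l)Z\in A$.

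Describing one draw costs entropy at most $\Lambda$. So \eqref{eq:good} and \eqref{eq:iso} give
\[
\E\,H(c_l\mid V(c_l)Z)\le O(\Lambda)+(1-p+o(1))m\Lambda .
\]
Thus $\E\,\Gamma(V(c_l);Z)\ge(p-39a-o(1))m\Lambda$, as required.
\end{proof}

\subsection{Removing the remaining information}

In this subsection a matrix of rank at most one in the first argument of $\Gamma$ acts on $\M$ by translation. Let $u,\psi$ be independent and uniform in $\F^n$. For a random matrix $X\in\M$ define
\[
\cR(X)=\E_u\Gamma(u\psi\tr;X),\qquad \cC(X)=\E_\psi\Gamma(u\psi\tr;X).
\]
These are the entropy gains from erasing a row, respectively a column, in a random direction.

\begin{lmm}\label{lmm:rc}
If $X$ has density at most $q^M$ with respect to the uniform measure on $\M$, then
\[
\big(n^2-H(X)\big)^2\le16\,(2+M\ln q)\,\cR(X)\,\cC(X).
\]
\end{lmm}

\begin{proof}
Let $Y$ have a density $f\le q^M$, and let $c$ be uniform in $\F$. For fixed $u$ and $\psi$, let $\Pi$ be the average over the translations by $cu\psi\tr$. Relative entropy dominates squared Hellinger distance, and $\Pi$ is an orthogonal projection that fixes $\sqrt{\Pi f}$. Hence
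\[
\Gamma(cu\psi\tr;Y)\ln q=\int f\ln\frac f{\Pi f}\ge\|\sqrt f-\sqrt{\Pi f}\|_2^2\ge\|\sqrt f-\Pi\sqrt f\|_2^2 .
\]
The characters of $\M$ are indexed by matrices $B$, and $\Pi$ kills the one indexed by $B$ exactly when $u\tr B\psi\ne0$. For $B\ne0$ this has probability at least $1/4$. The mean of the right-hand side over $u$ and $\psi$ is thus at least
\[
\tfrac14\mathrm{Var}(\sqrt f)\ge\tfrac18\|\sqrt f-1\|_2^2 .
\]
The elementary inequality $x\ln x-x+1\le(2+\max(\ln x,0))(\sqrt x-1)^2$ now gives
\begin{equation}\label{eq:one}
\E_{u,\psi}\Gamma(cu\psi\tr;Y)\ge\frac{n^2-H(Y)}{8(2+M\ln q)} .
\end{equation}

Let $\psi,u_1,\psi_1,u_2,\psi_2,\dots$ be independent uniform vectors, and let $c_1,c_2,\dots$ be independent uniform elements of $\F$. Freeze $\psi$ and the $u_j$. Put $Y_j=X+\sum_{l\le j}u_l\psi_l\tr$, and write $D=n^2-H(X)$. The density of $Y_j$ is at most $q^M$, and Lemma~\ref{lmm:gain}(i) gives $\E[n^2-H(Y_j)]\ge D-j\cR(X)$.

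Adding $(\sum_{j\le k}c_ju_j)\psi\tr$ gains no more entropy than adding $u\psi\tr$ with $u$ uniform. Therefore, for every $k$,
\[
\cC(X)\ge\sum_{j=1}^k\E\,\Gamma\Big(c_ju_j\psi\tr;X+\sum_{l<j}c_lu_l\psi\tr\Big)
\ge\sum_{j=1}^k\E\,\Gamma(c_ju_j\psi\tr;Y_{j-1}),
\]
where the second inequality is again Lemma~\ref{lmm:gain}(i). The law of $Y_{j-1}$ does not depend on $(u_j,\psi)$, so \eqref{eq:one} applies to each term. Letting $k\to\infty$,
\[
8(2+M\ln q)\,\cC(X)\ge\sum_{j\ge0}\big(D-j\cR(X)\big)_+ .
\]
If $\cR(X)=0$ this forces $D=0$. Otherwise the sum is at least $D^2/(2\cR(X))$.
\end{proof}

For nonzero vectors $u$ and $\varphi$, consider the abelian subgroups
\[
U_u=\{I+uz\tr:z\tr u=0\},\qquad U^*_\varphi=\{I+v\varphi\tr:\varphi\tr v=0\}
\]
of $G$. Both have order $q^{n-1}$. Let $\xi_u$ and $\xi^*_\varphi$ denote uniform elements of them.

\begin{lmm}\label{lmm:sim}
For every initial law and every integer $T\ge1$,
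\[
\sum_{t<T}\big(\cR(X_t)+\cC(X_t)\big)\le8T+n^{1+o(1)}D_0 .
\]
\end{lmm}

\begin{proof}
Let $X$ be a random element of $G$, and let $u,\varphi$ be uniform nonzero vectors independent of $X$. We first claim that
\begin{equation}\label{eq:mult}
\cR(X)\le1+\E_u\Gamma(\xi_u;X),\qquad \cC(X)\le1+\E_\varphi\Gamma(\xi^*_\varphi;X).
\end{equation}
The coset $U_uX$ has $q^{n-1}$ points and determines the $u$-fibre of $X$, which has $q^n$ points. This gives the first bound. For the second, $\psi=X\tr\varphi$ is a uniform nonzero vector independent of $X$. The pair $(\varphi,U^*_\varphi X)$ determines the pair $(\psi,X+\F^n\psi\tr)$. Since $H(\varphi)=H(\psi)$, we get
\[
H(X+\F^n\psi\tr\mid\psi)\le H(U_\varphi^*X\mid\varphi),
\]
where both entropies are those of the cosets. The second bound follows in the same way as the first.

Next, identify $U_{e_i}$ with $\F^{n-1}$, and let $g^{(i)}$ be a uniform row operation with target $i$. Its Fourier coefficient at a character of weight $k$ is
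\begin{equation}\label{eq:four}
1-\frac{kq}{(q-1)(n-1)} .
\end{equation}
Let $\zeta$ be a product of $m_0=\lceil n\ln(nq)\rceil$ independent copies of $g^{(i)}$, and sum its squared Fourier coefficients. The characters at which \eqref{eq:four} is nonnegative contribute at most $(1+qe^{-2m_0/n})^n\le2$. The others contribute at most $2$ when $q=2$, by symmetry, and at most $q^n4^{-m_0}\le1$ when $q\ge3$. So the collision probability of $\zeta$ is at most $4q^{1-n}$, and $H(\zeta)\ge n-3$. Since $H(\zeta X)\ge H(U_{e_i}X)+H(\zeta)$, we obtain
\[
\Gamma(\xi_{e_i};X)\le2+\Gamma(\zeta;X)\le2+m_0\Gamma(g^{(i)};X).
\]
Averaging over a uniform index $i$ gives
\begin{equation}\label{eq:coord}
\E_i\Gamma(\xi_{e_i};X_t)\le2+m_0\Delta_t .
\end{equation}

Let $s=\lceil18n\ln n\rceil$, let $B\sim\mathrm{Bin}(s,\frac12)$ be independent of the chain, and put $h=g_{t+B}\cdots g_{t+1}$. We have $h^{-1}U_{e_i}h=U_{h^{-1}e_i}$. By Lemma~\ref{lmm:weight}(ii), the line spanned by $h^{-1}e_i$ is within $1/n$ of uniform in total variation. Also $0\le\Gamma(\xi_u;X_t)\le n$. Apply Lemma~\ref{lmm:gain}(ii) with $B$ and $i$ frozen, and use \eqref{eq:mult} and \eqref{eq:coord}:
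\[
\cR(X_t)\le4+m_0\,\E\Delta_{t+B}+D_t-D_{t+s}.
\]
The same bound holds for $\cC(X_t)$, using the operations with source $j$ and the identity $h^{-1}U^*_{e_j}h=U^*_{h\tr e_j}$. Each bound sums over $t<T$ to at most $4T+(m_0+s)D_0$.
\end{proof}

\begin{prp}\label{prp:end}
Fix $0<a\le1/100$. If $\iota_0\le2n^{2-a}$ almost surely, then $\dtv(\mu^t,\pi)=o(1)$ for $t\ge n^{2-a/5}$.
\end{prp}

\begin{proof}
Let $T=\lceil n^{2-a/4}\rceil$. Suppose that $\iota_0\le M$ almost surely, where $\sqrt n\le M\le2n^{2-a}$. Then every $X_t$ has density at most $q^{M+3}$ on $\M$. By Lemma~\ref{lmm:sim}, some $t<T$ satisfies $\cR(X_t)+\cC(X_t)\le8+n^{1+o(1)}M/T$. Lemma~\ref{lmm:rc} yields
\[
D_T\le D_t\le n^2-H(X_t)\le n^{o(1)}\sqrt M\Big(1+\frac{nM}T\Big)\le Mn^{-a/5}.
\]
The negative part of $\iota_T$ has mean at most $1$, so Markov's inequality gives $\PP(\iota_T>Mn^{-a/6})=o(1)$. Condition $X_T$ on the complementary event. This changes its law by $o(1)$ in total variation, and the new law has information at most $Mn^{-a/6}+1\le Mn^{-a/7}$.

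Repeat this, starting from $M=2n^{2-a}$. After at most $14/a$ rounds, the law of the chain is within $o(1)$ of a law with information at most $\sqrt n$. By Lemma~\ref{lmm:gap}, a further $T$ steps bring the latter within
\[
q^{\sqrt n/2}\exp\Big(-\frac{cT}{n\ln n}\Big)=o(1)
\]
of $\pi$. The total time is at most $(14/a+1)T\le n^{2-a/5}$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The set $\{x:\mu^t(x)\ge n\pi(x)\}$ has $\pi$-measure at most $1/n$. Hence $\dtv(\mu^t,\pi)\ge\PP(\iota_t\ge\log n)-1/n$, and Lemma~\ref{lmm:count} gives \eqref{eq:low} for any $\delta<1$.

For \eqref{eq:up}, put $a=(\varepsilon/100)^2$ and $\delta=a/6$. Suppose first that $X_0$ is uniform on a set, so that $\iota_0$ is a constant $M$. Let
\[
t_1=\Big\lfloor\frac{(1-a)(M-2n^{2-a})_+}{\Lambda}\Big\rfloor,\qquad
t_2=\Big\lceil\frac{\sqrt a\,M+n^{2-a}/\sqrt a}{\Lambda}\Big\rceil .
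\]
For $t<t_1$, Lemma~\ref{lmm:count} with $\eta=a$ gives $\PP(\iota_t\ge n^{2-a})\ge1-1/n$. So $\Delta_{t+\tau}\ge(1-41a)\Lambda$ by Proposition~\ref{prp:drift}. It follows that
\[
\sum_{t\ge t_1}\Delta_{t+\tau}\le D_{t_1+\tau}\le M-(1-41a)\Lambda t_1\le42aM+3n^{2-a}\le42\sqrt a\,\Lambda t_2 .
\]
Hence some $t'<t_1+t_2$ satisfies $\Delta_{t'+\tau}\le42\sqrt a\,\Lambda$. A second use of Proposition~\ref{prp:drift} shows that
\[
\PP(\iota_{t'}\ge n^{2-a})\le40a+42\sqrt a\le\varepsilon/2 .
\]
Condition $X_{t'}$ on the complementary event. The resulting law has information at most $n^{2-a}+1$, so Proposition~\ref{prp:end} applies to it. We conclude that
\begin{equation}\label{eq:flat}
\dtv(\mu^t,\pi)\le\frac\varepsilon2+o(1)\qquad\text{for all }t\ge\frac{(1+\sqrt a)M}{\Lambda}+2n^{2-a/5}.
\end{equation}

Now let $\mu^0$ be arbitrary. Given $X_0$, let $\lambda$ be uniform in $(0,\mu^0(X_0)]$, and put $A_\lambda=\{x:\mu^0(x)\ge\lambda\}$. Then $\lambda$ has density $|A_\lambda|$, and given $\lambda$ the matrix $X_0$ is uniform on $A_\lambda$. Moreover,
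\[
\PP\big(\lambda|A_\lambda|<n^{-3}\big)\le\int_0^1\min\Big(|G|,\frac1{n^3\lambda}\Big)d\lambda=\frac{1+\ln(n^3|G|)}{n^3}=o(1).
\]
Outside this event, $M_\lambda=\log(|G|/|A_\lambda|)$ is at most $\iota_0+3\log n$. If in addition $\iota_0\le(1-\varepsilon)\Lambda t-n^{2-\delta}$, then $t$ satisfies the condition in \eqref{eq:flat} with $M=M_\lambda$, because $\Lambda\le1+\log_2n$. Averaging over $\lambda$ and using the convexity of total variation gives \eqref{eq:up}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{crl:coset} and Theorem~\ref{thm:main}]
Let $X_0$ be uniform on the starting coset. Then $\mu^t$ is constant on the left cosets of $K$, so projecting onto $G/K$ preserves its distance from the uniform measure. Since $\iota_0=\log[G:K]$, the corollary follows from Theorem~\ref{thm:general}. Theorem~\ref{thm:main} is the case $K=\{I\}$.
\end{proof}

\section{Some Applications}\label{sec:apps}

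\subsection{Gaussian elimination and hitting times}

Let $|x|$ be the least number of row operations whose product is $x$. For $q=2$ this is the CNOT complexity of $x$. The next result says that a random circuit with at most $T_n$ gates can be shortened by only $o(T_n)$ gates.

\begin{crl}\label{crl:geo}
If $X_0=I$, then $T_n^{-1}\max_{t\le T_n}(t-|X_t|)\to0$ in probability.
\end{crl}

\begin{proof}
Fix $\varepsilon\in(0,1)$. By Lemma~\ref{lmm:count}, the ball $\{x:|x|\le(1-\varepsilon)T_n\}$ has $\pi$-measure $o(1)$. By Theorem~\ref{thm:main}, the chain is outside this ball at time $\lceil(1+\varepsilon)T_n\rceil$ with probability $1-o(1)$. Since $t-|X_t|$ is nondecreasing, it is then at most $2\varepsilon T_n+1$ at all earlier times.
\end{proof}

This is the almost deterministic hitting envisaged in \cite{LNS}. For fixed $\theta\in(0,1)$, the nested sets $\{x:|x|\ge\theta T_n\}$ carry all but $o(1)$ of the stationary measure. By Corollary~\ref{crl:geo}, their hitting times are $(\theta+o(1))T_n$ in probability.

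\subsection{The product replacement chain}

For $k<n$, the first $k$ columns of $X_t$ form a list of $n$ vectors spanning $\F^k$. Each step adds a multiple of one vector to another. For $q=2$ this is the product replacement chain on generating $n$-tuples of $\mathbb Z_2^k$, studied in \cite{DS1}. Its state space is a homogeneous space of $G$ with $q^{nk+O(1)}$ points. By Corollary~\ref{crl:coset}, if $k\ge n^{1-o(1)}$ the chain has cutoff at time $nk/\Lambda$ from every starting tuple.

\subsection{Subspaces and flags}

Let $V_0\subseteq\F^n$ be a subspace of dimension $k$, with $\min(k,n-k)\ge n^{1-o(1)}$. The Grassmannian has $q^{k(n-k)+O(1)}$ points, so the chain $g_t\cdots g_1V_0$ has cutoff at time $k(n-k)/\Lambda$. For example, $(\frac14+o(1))n^2/\log_2n$ random CNOT gates are necessary and sufficient to turn a fixed binary linear code of rate $\frac12$ into an almost uniform one. In the same way, the chain on complete flags has cutoff at time $T_n/2$.

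\appendix

\section{The weight of a single vector}

The birth-and-death chain below is the one studied for $q=2$ in \cite{CG,BP}. We need only rough estimates, uniform in $q$.

\begin{lmm}\label{lmm:weight}
Let $K_t$ be the weight of $g_t\cdots g_1e_1$.
\begin{enumerate}
\item[(i)] $\E K_t\le e^{t/n}$, $\ \E K_t^2\le e^{3t/n}$ and $\ \E K_t^{-1}\le e^{-t/(2n)}+4/(n-1)$.
\item[(ii)] Let $h$ be a product of $\mathrm{Bin}(s,\frac12)$ independent uniform row operations, where $s=\lceil18n\ln n\rceil$. Let $v$ be an independent uniform vector of weight one. Then the law of $hv$ is within $1/n$, in total variation, of the uniform law on $\F^n\setminus\{0\}$.
\end{enumerate}
\end{lmm}

\begin{proof}
From weight $k$, the chain moves to $k+1$ and to $k-1$ with respective probabilities
\[
\frac{k(n-k)}{n(n-1)}\le\frac kn\qquad\text{and}\qquad\frac{k(k-1)}{(q-1)n(n-1)} .
\]
One step therefore multiplies the first two moments by at most $1+1/n$ and $1+3/n$. Let $P$ be the transition matrix of the weight and let $F(k)=1/k$. Then
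\begin{equation}\label{eq:F}
PF(k)=\frac1k-\frac{n+1}{n(n-1)(k+1)}+\frac{1+\mathbf 1_{k\ge2}/(q-1)}{n(n-1)} .
\end{equation}
Thus $PF\le(1-\frac1{2n})F+\frac2{n(n-1)}$, and iterating this completes the proof of (i).

In (ii), the vector $hv$ is uniform given its weight, by monomial invariance. Its weight is obtained by $s$ steps of the lazy chain $(I+P)/2$, which is monotone. By \eqref{eq:F},
\[
PF(k)-PF(k+1)\le\Big(1-\frac1{3n}\Big)\big(F(k)-F(k+1)\big).
\]
Couple monotonically a lazy chain $\tilde K$ started at $1$ and a stationary lazy chain $\tilde K'$. Then
\[
\E\big[F(\tilde K_s)-F(\tilde K'_s)\big]\le\Big(1-\frac1{6n}\Big)^s\le n^{-3}.
\]
The difference is nonnegative, and it is at least $n^{-2}$ unless the two chains agree.
\end{proof}

\section{A bound on the spectral gap}

For prime $q$, Kassabov \cite{Kas} found the sharp order $1/n$ for the generators $E_{ij}(\pm1)$. The following weaker bound covers our chain for all $q$.

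\begin{lmm}\label{lmm:gap}
There is an absolute constant $c>0$ such that, for $n\ge3$, every eigenvalue of the chain on functions of mean zero has modulus at most $1-c/(n\ln n)$.
\end{lmm}

\begin{proof}
Let $G$ act by left translation on the functions of mean zero, and let $\Pi_u$ be the projection onto the $U_u$-invariant ones. Consider an irreducible constituent. The subgroups $U_{e_1}$ and $U^*_{e_1}$ generate $G$, so their fixed spaces in this constituent meet trivially. These spaces have equal dimensions, because the two subgroups have the same order and their nontrivial elements are transvections, all conjugate in $G$. Each fixed space thus has at most half the dimension of the constituent. By Schur's lemma, $\E_u\Pi_u\le\frac12$ for a uniform nonzero $u$.

Let $f$ be an eigenfunction of mean zero and norm one, with eigenvalue $1-\gamma$. By \eqref{eq:four}, $\E_i\|f-\Pi_{e_i}f\|^2\le n\gamma$. With $h$ and $s$ as in Lemma~\ref{lmm:weight}(ii),
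\[
\E\|hf-f\|^2=2-2(1-\gamma/2)^s\le s\gamma .
\]
Moreover,
\[
\|f-\Pi_{h^{-1}e_i}f\|=\|hf-\Pi_{e_i}hf\|\le\|f-\Pi_{e_i}f\|+\|hf-f\| .
\]
Lemma~\ref{lmm:weight}(ii) now gives $\frac12-\frac1n\le2(n+s)\gamma$.

It remains to exclude eigenvalues near $-1$. Take the relation
\[
[E_{ij}(b),E_{jk}(b')]\,E_{ik}(-bb')=I
\]
with uniform distinct indices and uniform nonzero coefficients. It writes $I$ as a product of five row operations, each of which is uniform. Since five is odd, telescoping gives
\[
2=\|f+f\|\le5\,\E\|g_1f+f\|\le5\sqrt{2(2-\gamma)} .
\]
Hence $1-\gamma\ge-23/25$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHM} D.~Andr\'en, L.~Hellstr\"om and K.~Markstr\"om, On the complexity of matrix reduction over finite fields, \emph{Adv. in Appl. Math.} 39 (2007).

\bibitem{BH} A.~Ben-Hamou, Mixing time of a matrix random walk generated by elementary transvections, arXiv preprint (2025).

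\bibitem{BP} A.~Ben-Hamou and Y.~Peres, Cutoff for a stratified random walk on the hypercube, \emph{Electron. Commun. Probab.} 23 (2018).

\bibitem{BLPS} N.~Berestycki, E.~Lubetzky, Y.~Peres and A.~Sly, Random walks on the random graph, \emph{Ann. Probab.} 46 (2018).

\bibitem{BHS} G.~Blachar, J.~Hermon and J.~Salez, Cutoff on abelian groups, arXiv:2611.23180.

\bibitem{BCS} C.~Bordenave, P.~Caputo and J.~Salez, Cutoff at the ``entropic time'' for sparse Markov chains, \emph{Probab. Theory Related Fields} 173 (2019).

\bibitem{Chr} D.~Christofides, The asymptotic complexity of matrix reduction over finite fields, arXiv preprint (2014).

\bibitem{CG} F.~Chung and R.~Graham, Stratified random walks on the $n$-cube, \emph{Random Structures Algorithms} 11 (1997).

\bibitem{Dia} P.~Diaconis, The cutoff phenomenon in finite Markov chains, \emph{Proc. Natl. Acad. Sci. USA} 93 (1996).

\bibitem{DS1} P.~Diaconis and L.~Saloff-Coste, Walks on generating sets of abelian groups, \emph{Probab. Theory Related Fields} 105 (1996).

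\bibitem{DS2} P.~Diaconis and L.~Saloff-Coste, Logarithmic Sobolev inequalities for finite Markov chains, \emph{Ann. Appl. Probab.} 6 (1996).

\bibitem{EKL} D.~Ellis, G.~Kindler and N.~Lifshitz, An analogue of Bonami's lemma for functions on spaces of linear maps, and 2-2 games, \emph{Proc. STOC} (2023).

\bibitem{HHS} J.~Hermon, X.~Huang and J.~Salez, Cutoff for random walks on nilpotent groups, arXiv:2610.35561.

\bibitem{KV} V.~Kaimanovich and A.~Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983).

\bibitem{Kas} M.~Kassabov, Kazhdan constants for $\mathrm{SL}_n(\mathbb Z)$, \emph{Internat. J. Algebra Comput.} 15 (2005).

\bibitem{KMS} S.~Khot, D.~Minzer and M.~Safra, Pseudorandom sets in Grassmann graph have near-perfect expansion, \emph{Ann. of Math.} 198 (2023).

\bibitem{LNS} C.~Lancia, F.~R.~Nardi and B.~Scoppola, Entropy-driven cutoff phenomena, \emph{J. Stat. Phys.} 149 (2012); arXiv:1102.4517.

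\bibitem{LP} D.~Levin and Y.~Peres, \emph{Markov Chains and Mixing Times}, second edition, American Mathematical Society, 2017.

\bibitem{LuP} E.~Lubetzky and Y.~Peres, Cutoff on all Ramanujan graphs, \emph{Geom. Funct. Anal.} 26 (2016).

\bibitem{PMH} K.~Patel, I.~Markov and J.~Hayes, Optimal synthesis of linear reversible circuits, \emph{Quantum Inf. Comput.} 8 (2008).

\bibitem{PS} F.~Pedrotti and J.~Salez, The local product condition implies cutoff, arXiv:2607.05345.

\bibitem{Sal} J.~Salez, Cutoff for non-negatively curved Markov chains, \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem{Zhu} H.~Zhu, Cutoff for random Cayley graphs of finite groups, arXiv:2610.41347.

\end{thebibliography}

\end{document}
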